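# A Polynomial-Time Approximation Scheme for Two-Dimensional Guillotine Knapsack

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the two-dimensional guillotine geometric knapsack problem (2GGK), we are given a rectangular knapsack and $n$ rectangular items with profits. We seek a most profitable set of items that can be cut out of the knapsack by recursive edge-to-edge cuts. Approximation schemes were known only when the side lengths are small integers. Khan, Lonkar, Maiti, Sharma and Wiese asked whether the problem has a polynomial-time approximation scheme (PTAS). We show that it does. Our algorithm is deterministic, allows arbitrary profits and binary-encoded side lengths, and works both with and without rotations. The problem is strongly NP-hard, so no fully polynomial scheme exists unless P = NP. The main step is a method for filling any constant number of L-shaped regions from a common pool of items in polynomial time. Previously this was known only for a single region.

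## 1 Introduction

Cutting rectangles out of a sheet is among the oldest applications of combinatorial optimization [8]. In 2GGK, the input is a $W\times H$ knapsack and a set $I=\{1,\dots,n\}$ of *items*. Item $i$ is an open rectangle with positive integer width $w_i$, positive integer height $h_i$ and profit $p_i\ge 0$. All numbers are given in binary.

A *guillotine cut* is an axis-parallel segment that splits a rectangular piece in two. A packing is *guillotine separable* if recursive guillotine cuts that meet no item can leave at most one item in each piece. The goal is a guillotine separable packing of maximum profit. In the variant *with rotations*, items may be turned by $90^\circ$. Exact and heuristic methods for this problem have been studied since the work of Christofides and Whitlock [4].

The other two basic guillotine packing problems are well understood. Guillotine bin packing has an asymptotic approximation scheme, due to Bansal, Lodi and Sviridenko [2]. For guillotine strip packing, Khan, Lonkar, Maiti, Sharma and Wiese [14] gave a $(3/2+\varepsilon)$-approximation, which is essentially tight.

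For 2GGK, Abed et al. [1] gave a quasi-polynomial scheme for unit profits and quasi-polynomially bounded sides. Khan, Maiti, Sharma and Wiese [15] gave a pseudo-polynomial scheme, improving on the ratio $3+\varepsilon$ of Jansen and Zhang [11]. For binary-encoded sides only constant ratios were known, and the existence of a PTAS is posed as an open problem in [14].

### 1.1 Our Contribution

**Theorem 1.1.** *For every fixed $\varepsilon>0$ there is a deterministic polynomial-time $(1+\varepsilon)$-approximation algorithm for 2GGK, with or without rotations.*

If all items have unit height and unit profit, then deciding whether they all fit is Bin Packing. Hence there is no fully polynomial scheme unless P = NP.

As in [15], we first show that some near-optimal packing consists of constantly many containers and L-shaped regions, which we call *frames*. The difficulty is to fill the frames. Gálvez et al. [6] gave a PTAS for one such region and raised the case of constantly many as an open question. A frame may alternate between horizontal and vertical items $\Omega(n)$ times, with exact fits at many different scales. Different frames compete for the same items, and they may need the horizontal and the vertical items in unrelated orders. A dynamic program therefore cannot simply sweep through the items once.

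We resolve this in three steps.

1. We enumerate polynomially many ways to decide which side of each item may lie along a frame.
2. We color each arm of a frame by list scheduling and delete the cheapest color. This frees space at every point of the arm. The amount of free space defines a *scale* that only grows along the arm.
3. We run all frames on a common clock, namely the sum of the scales of a frame's two arms. At each time, the items used in the past are separated from those used in the future by a set with a constant-size description, up to the contents of constantly many containers.

A dynamic program can then fill all frames at once.

The synchronization in Section 3 is the main new idea. Several supporting tools have known origins. The decomposition into boxes and L-shaped regions follows [15], although we prove the version we need from scratch. Deleting an item to pay for rounding thinner ones comes from [6]. We also use the linear grouping of Kenyon and Rémila [13], the enumeration of profits per class of Chekuri and Khanna [3], the shifting technique [10], and Graham's list scheduling [9].

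### 1.2 Other related work

Without the guillotine constraint, Gálvez et al. [6] gave a $(17/9+\varepsilon)$-approximation for geometric knapsack, and a $(4/3+\varepsilon)$-approximation is known in pseudo-polynomial time [7]. For that problem with rotations, Kar, Khan and Wiese [12] recently obtained a PTAS for unit profits and ratio $1.497+\varepsilon$ for general profits. These results concern a different set of feasible packings and do not give a scheme for 2GGK.

## 2 Containers and frames

Let $k=1/\varepsilon\ge100$ be an integer, let $N=\max\{W,H\}$, and let OPT be the optimal profit. Constants in $O(\cdot)$ are absolute, and $O_\varepsilon(1)$ denotes a bound depending only on $\varepsilon$. It suffices to find a packing of profit $(1-O(\varepsilon))\mathrm{OPT}$.

We delete the items that do not fit in the knapsack. We then delete those of profit below $\varepsilon\max_i p_i/n$ and round profits down to powers of $1+\varepsilon$. This loses $O(\varepsilon)\mathrm{OPT}$ and leaves $O_\varepsilon(\log n)$ distinct profits. The width and height of a packed item refer to its orientation in the packing.

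**Definition 2.1 (Containers).** An $a\times b$ box with a set of items is

- a *horizontal container* if every item has width at most $a$ and the heights sum to at most $b$;
- a *vertical container* if every item has height at most $b$ and the widths sum to at most $a$;
- an *area container* if every item has width at most $2\varepsilon a$ and height at most $2\varepsilon b$, and the total area is at most $ab$.

Area containers may be slightly overfull. We trim them in Section 3.1.

**Definition 2.2 (Chains and frames).** A *chain* in a box is a sequence of *slabs*, each cut off from the remaining rectangle by one guillotine cut. Horizontal slabs are taken from the bottom and vertical slabs from the left. The final remainder is the *core*.

A *frame* is a chain in which each slab holds one item and is exactly as thick as that item. Its horizontal items form one *arm* and its vertical items form the other. A frame in an $a\times b$ box is *long* if its horizontal items have width above $a/2$ and its vertical items have height above $b/2$.

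For a horizontal slab, and for an item in a horizontal slab or container, *length* means width and *thickness* means height. In the vertical case the two are exchanged.

The length available to a slab is the corresponding side of the box minus the total thickness of the earlier slabs of the other direction. So postponing, thinning or removing a slab never shortens another slab.

**Definition 2.3 (Skeleton).** A *skeleton* is a rooted tree whose nodes are boxes, with the root fitting in the knapsack. Each node is one of the following:

- a leaf, which is empty or a container;
- a node with two children that fit in it side by side or one above the other;
- a node carrying a frame, with one child that fits in the core.

**Lemma 2.4 (Structural lemma 1).** *There is a skeleton with $O_\varepsilon(1)$ nodes whose frames are long and whose items have profit $(1-O(\varepsilon))\mathrm{OPT}$.*

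### 2.1 Proof of Structural Lemma 1

Let $\theta=\theta(\varepsilon)$ be the constant from Appendix A; its inverse is an integer. Call a box with a non-overlapping packing *fine* if all its items have height at most $\theta$ times its height, or all have width at most $\theta$ times its width. The next lemma is the structure underlying [13]. We prove it in Appendix A.

**Lemma 2.5.** *A fine box can be split by guillotine cuts into $O_\varepsilon(1)$ containers and empty boxes, losing an $O(\varepsilon)$ fraction of its profit. One of the empty boxes has sides at least $\varepsilon$ times those of the original box.*

**Observation 2.6.** *Given objects of total profit $p$ and a function $g:\mathbb N\to\mathbb N$, there is a number $K\geq1$, bounded in terms of $\varepsilon$ and $g$, such that any $g(K)$ objects outside the $K$ most profitable ones have total profit at most $\varepsilon p$.*

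*Proof.* Let $K_0=1$ and $K_{j+1}=K_j+g(K_j)$. For some $j<k$, the objects whose rank by profit lies in $(K_j,K_{j+1}]$ have total profit at most $\varepsilon p$. Take $K=K_j$. ∎

**Lemma 2.7.** *Consider a chain whose slabs contain packings of total profit $p$. At a loss of $O(\varepsilon)p$, it can be replaced by a chain in the same box, with a core at least as large, that consists of $O_\varepsilon(1)$ consecutive parts. Each part is an original slab with its contents, a fine slab, or a long frame.*

*Proof.* Let $\zeta=\theta/2$ and $k_0=9\zeta^{-k}/\theta$. Apply Observation 2.6 to the slabs with $g(K)=k_0(K+1)$, and keep the $K$ most profitable slabs unchanged. They split the chain into at most $K+1$ subchains, and in each we can afford to empty any $k_0$ slabs.

We first describe a *grouping operation* on the horizontal slabs of a chain. These slabs occupy consecutive intervals of $[0,t]$, where $t$ is their total thickness. If $t=0$, we do nothing and call the whole chain the *head*.

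Otherwise choose $j\in\{1,\dots,k\}$ so that the slabs inside $[\zeta^jt,\zeta^{j-1}t]$ have least profit, and empty them. This costs at most an $\varepsilon$ fraction. Put $z=\zeta^jt$. Also empty the at most $\zeta^{-k}$ slabs that have a multiple of $z$ in their interior, and split them at these multiples. Let *cell* $r$ consist of the slabs inside $[rz,(r+1)z]$. Cells $1,\dots,1/\zeta-1$ are empty. We now merge slabs as follows.

- Merge cells $1,\dots,1/\zeta-2$ into one empty *spare slab*, placed at the position of their last slab. Its thickness is at least $z/\theta$.
- Merge each later cell $r$ into one slab, placed at the position of its last slab. Replace its contents by those of cell $r+1$, if that cell exists. They fit, because the slabs of cell $r+1$ come later and hence are no longer.
- After the spare slab, merge consecutive vertical slabs.

Horizontal slabs are only postponed and the total thicknesses do not change. So the chain stays feasible and has the same core. Call the part before the spare slab the *head*. Its horizontal slabs have total thickness $z\le\zeta t$.

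At most $2\zeta^{-k}$ merged slabs follow the spare slab. In each, empty the at most $1/\theta$ constituent slabs that are thicker than $\theta$ times the merged slab. The merged slab is then fine. Apart from the cheapest range, the operation empties at most $k_0/3$ slabs.

Now fix a subchain, in a box of size $a\times b$. Apply the operation three times:

1. to the vertical slabs of the subchain;
2. to the horizontal slabs of the resulting head, with parameter $z=z_1$;
3. to the vertical slabs of the new head.

After the first application, the vertical thickness of the head is at most $\zeta a$. So the second spare slab has length at least $(1-\zeta)a$. Similarly, the third has length at least $(1-\zeta)b$.

Consider the items of width at most $a/2$ in the horizontal slabs of the final head. They have total area at most $az_1$ and heights at most $z_1$. By Lemma A.1 they fit in the second spare slab within height $4z_1$, and that slab is then fine. The remaining items in these slabs have width above $a/2$. No two of them lie side by side, so each can be given its own slab. Treat the vertical slabs in the same way, using the third spare slab. The final head becomes a long frame. ∎

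Consider the binary tree of pieces of a guillotine packing, and mark a subtree that contains the root and has at most $m$ leaves. Deleting its leaves and branching nodes leaves fewer than $2m$ paths. The unmarked children along a path form a chain, since the two sides of a cut can be swapped.

To *simplify around the marked subtree*, we apply Lemma 2.7 to these chains and Lemma 2.5 to the resulting fine slabs. This loses an $O(\varepsilon)$ fraction of the profit. It gives a skeleton with $O_\varepsilon(1)\cdot m$ nodes, in which only the marked leaves and the retained original slabs remain to be treated.

**Lemma 2.8.** *Every guillotine packing in a box can be turned into a skeleton in that box with $O_\varepsilon(1)$ nodes and long frames, losing an $O(\varepsilon)$ fraction of the profit and at most $k_1=O_\varepsilon(1)$ further items.*

*Proof.* Scale the two axes so that the box is a unit square. We define below a function $\mu(\beta)<\beta$. Let $\beta_0=1$ and $\beta_{j+1}=\mu(\beta_j)$. For some $j<2k$, the items with a side in $(\beta_{j+1},\beta_j)$ carry at most an $\varepsilon$ fraction of the profit. Delete them, and write $\beta=\beta_j$ and $\mu=\beta_{j+1}$.

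Mark the pieces whose sides are both at least $\beta$. The marked subtree has at most $\beta^{-2}$ leaves. Call a piece *flat* if all its items have height at most $\mu$, and *slim* if all have width at most $\mu$.

An unmarked child of a marked piece is flat if the cut is horizontal and slim if the cut is vertical. Hence a marked leaf that is cut further is itself flat or slim. Any other marked leaf holds at most one item, which we delete.

Simplify around the marked subtree. At most $K'$ flat or slim pieces remain to be treated, where $K'\ge1$ depends only on $\beta$ and $\varepsilon$. Define $\mu(\beta)=\theta\varepsilon^2\beta^2/K'$.

Every marked leaf is empty or fine. So Lemma 2.5 gives an empty box $E$ with both sides at least $\varepsilon\beta$.

A flat piece of height at least $\mu/\theta$ is fine. From each lower flat piece, move the items of width at most $\mu$ to $E$. Its other items have width at least $\beta$, so at most $1/(\beta\theta)$ of them are higher than $\theta$ times the piece. Delete these, which makes the piece fine. Treat slim pieces symmetrically, and apply Lemma 2.5 to all fine pieces.

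The items moved to $E$ have sides at most $\mu\le\varepsilon^2\beta$ and total area at most $K'\mu/\theta=(\varepsilon\beta)^2$. Thus $E$ is an area container. ∎

*Proof of Lemma 2.4.* In an optimal packing, mark the pieces containing one of the $K$ most profitable packed items, and simplify around them. Each of these items gets its own container. The number of original slabs that remain is bounded by a function $q(K)$ depending only on $K$ and $\varepsilon$. Apply Lemma 2.8 to each such slab. Choose $K$ by Observation 2.6 with $g(K)=k_1q(K)$. Then the further deleted items have profit at most $\varepsilon\mathrm{OPT}$. ∎

### 2.2 Choosing the length side of each item

An item may be useful in one arm because of its width and in another because of its height. A *role function* $\rho$ selects one of the two sides of each item. We write $\lambda_i$ for the selected side and $d_i$ for the other. A skeleton *respects* $\rho$ if every item in a frame is placed with its selected side as its length.

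**Lemma 2.9.** *In polynomial time we can compute a list of role functions, one of which is respected by a skeleton with $O_\varepsilon(1)$ nodes and profit $(1-O(\varepsilon))\mathrm{OPT}$. In this skeleton, the area containers are only required to satisfy Definition 2.1 after both their sides are stretched by $1+\varepsilon$.*

*Proof.* We start from Lemma 2.4. To *guess* an object means to try all of polynomially many candidates.

Divide side lengths into classes $[(1+\varepsilon)^j,(1+\varepsilon)^{j+1})$. Since the frames are long, the lengths of their items lie in a set $\Gamma$ of $O_\varepsilon(1)$ classes. Guess $\Gamma$. If an item has exactly one side in a class of $\Gamma$, select that side. If it has none, it is in no frame and its role is irrelevant. Call the other items *ambiguous*. The *shape* of an ambiguous item is the ordered pair of the classes of its sides.

*Making items exchangeable.* Consider an arm, a horizontal container or a vertical container. Fix a shape and a choice of length side, and list the corresponding items there in order. Delete the items in the cheapest residue class of positions modulo $k$. *Freeze* the fewer than $k$ items before the first deleted one, or all items if none is deleted. There are $O_\varepsilon(1)$ frozen items in total. Guess them and their roles.

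Call the position of any other listed item that remains a *slot*. The *role* of a slot is the side of its item that serves as the length. We may put into a slot any item of the same shape whose side of that role is no longer than the original one. Indeed, if the thicknesses lie in $[u,(1+\varepsilon)u)$, each deleted item frees at least $u$, while the following $k-1$ slots grow by less than $\varepsilon u$ each. So no partial sum of thicknesses increases.

The position of an ambiguous item in an area container is also a slot, whose role is the first side. Replacements there are covered by the stretching in the statement.

*Guessing the number of slots.* A *type* $t$ consists of a shape and a profit $p_t$. There are $T=O_\varepsilon(\log n)$ types. Let $m_t$ be the number of slots of type $t$. Guess $P$ with $P\le\mathrm{OPT}<2P$, and guess the integers $\lceil m_tp_tT/P\rceil$. They sum to at most $3T$, so there are at most $2^{4T}$ choices. They give integer upper bounds $\hat m_t\ge m_t$ with $\sum_t\hat m_tp_t\le3\,\mathrm{OPT}$.

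*Guessing the roles.* Fix $t$. For $o\in\{1,2\}$, let list $o$ consist of the unfrozen items of type $t$, sorted by increasing side $o$. We may assume that slots of role $o$ hold items among the first $\hat m_t$ of list $o$. Otherwise one of those first items is unused and can be exchanged in, and this process terminates.

Divide these first $\hat m_t$ positions into at most $k$ consecutive groups of size at most $z=\lceil\hat m_t/k\rceil$. Partition the items that occur in some group according to their groups in both lists, counting "no group" as a value. This gives at most $(k+1)^2$ sets $C$, of total size at most $2\hat m_t$.

For each $C$, guess the largest number of the form $\lfloor j|C|/k\rfloor$, with $0\le j\le k$, that is at most the number of items of $C$ in slots of role 1. Give role 1 to that many items of $C$ and role 2 to the rest. Over all types there are $2^{O_\varepsilon(T)}$ choices, which is polynomial.

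Vacate at most $\varepsilon|C|$ slots of role 1 for each $C$. Then, for each role $o$, we can choose new items of role $o$ that have the same count in each set $C$ as the old items in slots of role $o$.

Sort the old and the new items by list $o$. The $j$-th new item and the $j$-th old item lie in the same group. If $z=1$, they coincide. Otherwise $z\le2\varepsilon\hat m_t$, and we put the $j$-th new item in the slot of the $(j+z)$-th old item, which lies in a later group. The first $z$ slots are vacated.

At most $6\varepsilon\hat m_t$ slots of type $t$ are vacated. The total loss is therefore $O(\varepsilon)\mathrm{OPT}$. ∎

## 3 Polynomial-time approximation scheme

We first define the discrete objects used by the algorithm. The *basic lengths* are

$$jd/n\quad(d\text{ an item side},\ 1\le j\le n^2)\qquad\text{and}\qquad j2^e\quad(1\le j\le32k,\ -3\le e\le\log_2N),$$

where $j$ and $e$ are integers. A *bin* is one of the following.

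- A *stack* has a direction, a length equal to an item side, a unit $u=d/n$ for an item side $d$, and an integer capacity $m\le n^2$. Its thickness is $mu$. It admits items of at most its length, and an item of thickness $d'$ uses $\lceil d'/u\rceil$ units.
- An *area bin* has basic side lengths $a,b$ and capacity $(k-6)n$. It admits items of width at most $3\varepsilon a$ and height at most $3\varepsilon b$. An item of area $v$ uses $\lceil knv/(ab)\rceil$ units.

There are polynomially many bins. Admitted items that respect the capacity of a bin have a guillotine packing in it. For area bins this follows from Lemma A.1.

A *discrete skeleton* is a skeleton with bins in place of containers and, in place of frames, chains whose slabs are stacks or empty.

Given a role function $\rho$, a *range* is a set of the form
$$\{i\in I:\rho(i)\in R,\ \lambda_i\in J,\ d_i\le d\},$$
where $R$ is a set of roles, $J$ is an interval and $d$ is a number. There are $O(n^3)$ distinct ranges. A set is *$K$-simple* if it is a union of at most $K$ ranges.

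**Lemma 3.1 (Structural lemma 2).** *There is $K=O_\varepsilon(1)$ such that, for some role function in the list of Lemma 2.9, there exist*

- *a discrete skeleton with at most $K$ nodes and profit $(1-O(\varepsilon))\mathrm{OPT}$;*
- *$K$-simple sets $\emptyset=S_0\subseteq S_1\subseteq\dots\subseteq S_T=I$;*
- *a cutting time in $\{0,\dots,T\}$ for every stack in a chain, non-decreasing along each chain.*

*Say that item $i$ arrives at the first time $t$ with $i\in S_t$. The window of a stack in a chain is the smallest interval containing its cutting time and the arrival times of its items. Then:*

1. *Every side of a node, and every partial sum of the thicknesses of one direction in a chain, is a sum of at most $K$ basic lengths.*
2. *Every time lies in at most $K$ windows.*

### 3.1 Proof of Structural Lemma 2

Take the skeleton and the role function of Lemma 2.9. Let $M=O_\varepsilon(1)$ be the number of arms. If $M=0$, only Step 4 is needed. For an arm $\alpha$, let $\bar\alpha$ be the other arm of its frame.

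#### Step 1: Scales and phases

Fix a frame. A *run* is a maximal sequence of consecutive items of the same direction. As long as some item fits in the next run of its direction, move it there. This keeps the frame feasible. It terminates, since each move either reduces the number of runs or sends an item to a later run.

A *round* is a horizontal run followed by a vertical run. Only the first horizontal run and the last vertical run may be empty.

Color each arm with $k$ colors. Go through its items in order, and give each item a color of currently least *load*, that is, least total thickness. At any point, the *scale* of the arm is $\lfloor\log_2\Phi\rfloor$, where $\Phi$ is the least load. The *pending* items are the most recent items of the $k$ colors.

When a color received its most recent item, its load was least, and hence at most the present $\Phi$. So if the scale is $s$, then:

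**(A)** Every color has load at least $2^s$. Each earlier item that is not pending has thickness below $2^{s+1}$, and together these items have thickness below $k2^{s+1}$.

*Phase $0$* consists of the first $k+1$ rounds. If further rounds exist, all colors of both arms are then in use, so both scales are at least $0$. Each later phase ends with the first round after which both scales are larger than at the start of the phase, or with the last round. Let $m$ be the last phase of the frame.

For $1\le\varphi\le m$, let $s_\alpha(\varphi)$ be the scale of $\alpha$ at the start of phase $\varphi$. Let $\ell_\alpha(\varphi)$ be the length available to $\alpha$ at that point. The function $s_\alpha$ is strictly increasing. These numbers, the colors and the pending items always refer to the frame as it is now, even after we modify it.

For $1\le\varphi\le m-2$, put $J_\alpha(\varphi)=(\ell_\alpha(\varphi+2),\ell_\alpha(\varphi)]$. Then:

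**(B)** Every item of $\alpha$ in phase $\varphi$ has its length in $J_\alpha(\varphi)$.

**(C)** The interval $J_\alpha(\varphi)$ has length at least $2^{s_{\bar\alpha}(\varphi)+1}$.

For (B), the next run of the item's direction lies in phase $\varphi$ or $\varphi+1$, and the item does not fit there. For (C), let $\bar s=s_{\bar\alpha}(\varphi)$. During these two phases, the least load of $\bar\alpha$ grows from below $2^{\bar s+1}$ to at least $2^{\bar s+2}$.

#### Step 2: Constantly many slabs per phase

Delete the least profitable color of every arm, losing at most an $\varepsilon$ fraction of the profit. At the start of each phase $\varphi\ge1$, insert two slabs for each arm $\alpha$, where $s=s_\alpha(\varphi)$:

- an empty *spacer* of thickness at most $2^{s-3}$, to be fixed in Step 4;
- a *reserve* of thickness $2^{s-3}$.

Consider the rounds of a phase $\varphi\geq 1$ other than its last round. By the definition of a phase, some arm $\alpha$ keeps its scale $s$ throughout these rounds. By (A), apart from $k$ items, its items there have total thickness below $k2^{s+1}$.

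Group its runs greedily into consecutive groups such that each group, without its first run, has thickness at most $2^{s-3}$. Each new group is charged to thickness above $2^{s-3}$, and these charges are disjoint. So there are at most $17k+1$ groups. Move all items of a group to its first run.

To check feasibility, consider any point in a phase in which $\alpha$ has starting scale $s$. Compared with the original frame, the total thickness of $\alpha$ up to this point changes as follows.

- The deleted color removes at least $2^s$, by (A).
- Spacers and reserves add at most $2\sum_{s'\le s}2^{s'-3}\le2^{s-1}$.
- Moving items within a group adds at most $2^{s-3}$.

So this total does not increase. Hence all items still fit, the core does not shrink, and the reserve of $\alpha$ in phase $\varphi$ has length at least $\ell_\alpha(\varphi)$.

Within each phase, merge consecutive items of the same direction into one slab. Every phase, including phase $0$, now has $O(k)$ slabs.

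#### Step 3: Moving items to reserves

An arm *accepts* item $i$ if $i$ may be placed in its direction with length $\lambda_i$ and thickness $d_i$. With rotations, every arm accepts every item. Without rotations, an arm accepts exactly the items of one role. For every input item define

$$A_i=\max\{s_\alpha(\varphi):\alpha\text{ accepts }i,\ \varphi\ge1,\ \ell_\alpha(\varphi)\ge\lambda_i\},\qquad \operatorname{lev}(i)=\max\{A_i,\log_2d_i\},$$

with $\max\emptyset=-\infty$. Among the items accepted by a given arm, $A_i$ is a non-increasing function of $\lambda_i$.

Let $c=\lceil\log_2(24kM)\rceil$. Consider an item $i$ of arm $\alpha$ in a phase $\varphi$ that is not the last phase of its frame. If
$$\max\{s_\alpha(\varphi+1),\log_2d_i\}\le A_i-c,$$
move $i$ to the reserve of an arm and phase that attain $A_i$. That reserve is long enough. Each item is moved at most once.

We check that a reserve of scale $s$ is also thick enough. The items it receives from an arm $\alpha$ all precede the last phase $\varphi'$ with $s_\alpha(\varphi')\le s-c$, and each has thickness at most $2^{s-c}$. By (A), they have total thickness at most $k2^{s-c+1}+k2^{s-c}$. Over all arms this is at most $3kM2^{s-c}\le2^{s-3}$.

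From now on, a moved item belongs to the arm and phase of its reserve. If these are $\alpha$ and $\varphi$, then $\operatorname{lev}(i)=A_i=s_\alpha(\varphi)$. Moreover $\lambda_i\le\ell_\alpha(\varphi)$, and if phase $\varphi+1$ exists, then $\lambda_i>\ell_\alpha(\varphi+1)$ by the maximality of $A_i$. So (B) remains true.

Every item $i$ of $\alpha$ in a phase $\varphi\ge1$ now also satisfies:

**(D)** $\operatorname{lev}(i)\ge s_\alpha(\varphi)$.

**(E)** If $\varphi$ is not the last phase, then $\operatorname{lev}(i)\le\max\{s_\alpha(\varphi+1),\log_2d_i\}+c$. If $i$ was moved, then $\operatorname{lev}(i)=s_\alpha(\varphi)$.

Here (D) holds because $\lambda_i\le\ell_\alpha(\varphi)$. For an unmoved item, (E) holds because the condition for moving it failed.

#### Step 4: Discretization

We replace each nonempty slab, and each horizontal or vertical container, by at most $k$ stacks. If it has fewer than $k$ items, each item gets its own stack.

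Otherwise delete the least profitable of its $k$ thickest items, and let $d$ be that item's thickness. Give the other $k-1$ their own stacks. Put the rest in one stack with unit $d/n$ and exactly the capacity they need, which is at most $n^2$. Rounding to units adds at most $d$. So the stacks together are no thicker than the items were, and the loss is at most an $\varepsilon$ fraction. The length of each stack is that of its longest item.

For a nonempty area container, round each side down to a number $j2^e$ with $k\le j<2k$. This is a basic length, and each side shrinks by a factor of at most $1+\varepsilon$. The resulting area bin admits all the items, since $2\varepsilon(1+\varepsilon)^2\le3\varepsilon$. They use at most $(1+\varepsilon)^4kn+n$ units, and each uses an $O(\varepsilon)$ fraction of the capacity. By Observation A.2, we can meet the capacity at the loss of an $O(\varepsilon)$ fraction.

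Next we fix the spacers, in order along each arm. Consider the start of a phase with scale $s$. At most $k$ earlier slabs contained a pending item, and they have become at most $k^2$ stacks. All other earlier stacks and spacers of the arm have total thickness at most $k2^{s+1}+2^s$, by (A) and Step 2. Choose the spacer so that it rounds this last total up to a multiple of $2^{s-3}$, which is a basic length or zero.

The thickness of the arm up to and including the spacer is now a sum of at most $k^2+1$ basic lengths. Each phase has $O(k^2)$ stacks. So every partial sum of thicknesses is a sum of $O(k^2)$ basic lengths.

Finally, shrink the nodes of the skeleton bottom-up to their minimum sizes. At a node with two children, each side is a sum or a maximum of the children's sides. At a node with a chain, the width is the maximum of the following numbers:

- the total vertical thickness plus the width of the child;
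- for each horizontal stack, its length plus the vertical thickness before it.

The height is symmetric. There are $O_\varepsilon(1)$ nodes, so property 1 of Lemma 3.1 follows.

#### Step 5: The clock

The stacks of phase $0$ get cutting time $0$. Those of a phase $\varphi\ge1$ get cutting time
$$s_\alpha(\varphi)+s_{\bar\alpha}(\varphi)+1.$$
These times strictly increase with $\varphi$. Let $T$ be one more than the largest cutting time of any phase, and set $S_T=I$.

Fix $t<T$. The *current phase* of a frame is its last phase with cutting time at most $t$. Consider an arm $\alpha$ whose current phase is $\varphi^*\ge1$, and write
$$s=s_\alpha(\varphi^*),\qquad \bar s=s_{\bar\alpha}(\varphi^*),\qquad D=k2^{\bar s+1}.$$

Let $U_\alpha(t)$ be the set of reals within distance $D$ of one of $\ell_\alpha(1),\dots,\ell_\alpha(\varphi^*)$. These lengths are obtained by subtracting partial sums of the thicknesses of $\bar\alpha$ from a side of the frame. By (A), apart from $k$ pending items, those thicknesses sum to less than $D$. Hence $U_\alpha(t)$ is a union of at most $k+1$ intervals, each of length at most $3D$.

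Define
$$R_\alpha(t)=\{i\in I:\ \alpha\text{ accepts }i,\ \lambda_i\in U_\alpha(t),\ \operatorname{lev}(i)\le s+c+1\}.$$
If $\varphi^*=0$, put $R_\alpha(t)=\emptyset$. Let $S_t=\bigcup_\alpha R_\alpha(t)$.

These sets grow with $t$, and $S_0=\emptyset$. An upper bound on $\operatorname{lev}(i)$ amounts to a lower bound on $\lambda_i$ and an upper bound on $d_i$. So $S_t$ is $M(k+1)$-simple.

**Claim 3.2.** *For $t<T$, each frame has only $O(k)$ phases that have cutting time at most $t$ and contain an item outside $S_t$.*

*Proof.* Consider the at most $2k$ items that are pending at the start of the current phase $\varphi^*$. Let $1\le\varphi\le\varphi^*-2$ be such that, in Step 1, neither phase $\varphi$ nor phase $\varphi+1$ contained one of them. This excludes only $O(k)$ phases.

Let $i$ be an item of arm $\alpha$ in phase $\varphi$, and define $s,\bar s,D$ as above. By (A), the interval $J_\alpha(\varphi)$ has length below $D$. So (B) gives $\lambda_i\in U_\alpha(t)$.

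If $i$ was moved to a reserve, then $\operatorname{lev}(i)\le s$. Otherwise $i$ is not pending, so $d_i<2^{s+1}$, and (E) gives $\operatorname{lev}(i)\le s+c+1$. In both cases $i\in R_\alpha(t)$. ∎

**Claim 3.3.** *For $t<T$, each frame has only $O_\varepsilon(1)$ phases that have cutting time above $t$ and contain an item of $S_t$.*

*Proof.* Fix arms $\alpha$ and $\alpha'$, possibly equal. Ignore the last two phases of $\alpha'$. Suppose that phase $\varphi$ of $\alpha'$ has cutting time above $t$ and contains an item $i\in R_\alpha(t)$. Define $s,\bar s,D$ for $\alpha$ as above.

By (D),
$$s_{\alpha'}(\varphi)\le\operatorname{lev}(i)\le s+c+1.$$
Comparing the cutting time of $\varphi$ with that of the current phase of $\alpha$ gives
$$s_{\alpha'}(\varphi)+s_{\bar\alpha'}(\varphi)\ge s+\bar s+1.$$
Therefore $s_{\bar\alpha'}(\varphi)\ge\bar s-c$. By (C), the interval $J_{\alpha'}(\varphi)$ has length at least $D/(k2^c)$. By (B), it meets $U_\alpha(t)$.

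The intervals $J_{\alpha'}(\varphi)$ are pairwise disjoint for even $\varphi$, and also for odd $\varphi$. So each of the $k+1$ intervals of $U_\alpha(t)$ meets at most $2(3k2^c+2)$ intervals of this length. Summing over the choices of $\alpha$ and $\alpha'$ proves the claim. ∎

Now suppose that the window of a stack contains $t$. Then one of three cases holds.

- Its cutting time is $t$. This concerns at most one phase per frame.
- Its cutting time is below $t$, and it has an item outside $S_{t-1}$. Claim 3.2 applies at time $t-1$.
- Its cutting time is above $t$, and it has an item in $S_t$. Claim 3.3 applies.

There are $O_\varepsilon(1)$ frames, and each phase has $O(k^2)$ stacks. This proves property 2 and completes the proof of Lemma 3.1. ∎

### 3.2 Algorithm

Let $K$ be as in Lemma 3.1, and let $\mathcal D$ be the set of sums of at most $K$ basic lengths, including $0$. We try every role function in the list of Lemma 2.9.

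We also try every tree with at most $K$ nodes, together with the node types, side lengths in $\mathcal D$, and the bins at its leaves. We require that children fit in their parents, that bins fit in their leaves, and that the root fits in the knapsack. There are polynomially many choices. The chains and the assignment of items are found by a dynamic program.

Let $\mathcal F$ be the family of sets $S\cup(S'\cap\{1,\dots,j\})$, where $S$ and $S'$ are $K$-simple and $0\le j\le n$. A *state* consists of the following.

- A set $S\in\mathcal F$ of *processed* items.
- For each chain, the total thicknesses $x,y\in\mathcal D$ of its vertical and horizontal slabs so far. If its node has size $a\times b$ and its child has size $a'\times b'$, we require $x\le a-a'$ and $y\le b-b'$.
- The remaining capacity of each bin at a leaf.
- At most $K$ *open* stacks, each with its remaining capacity and a flag saying whether it has been cut.

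There are polynomially many states. Initially $S=\emptyset$, all thicknesses are zero, the leaf bins are empty, and no stack is open. The following moves are allowed whenever they lead to a state.

1. **Open** a new empty, uncut stack.
2. **Cut** an uncut open stack from a chain, and flag it as cut. A horizontal stack must have length at most $a-x$, and $y$ increases by its thickness. Vertical stacks are symmetric.
3. **Skip** space, by increasing $x$ or $y$ in one chain.
4. **Close** a stack that has been cut, removing it from the state.
5. **Advance** from $S$ to a proper superset $S'\in\mathcal F$. Optionally, place one item of $S'\setminus S$, in a permitted orientation, in a leaf bin or open stack that admits it and has enough capacity. This earns the item's profit.

The processed set never shrinks, and it grows whenever profit is earned. So the state graph has no cycle of positive profit. We compute a most profitable path from the initial state to a state with no open stack, for example by the Bellman–Ford algorithm. We return the best packing over all choices.

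*Proof of Theorem 1.1.* The running time is polynomial in the input size for fixed $\varepsilon$.

Every such path gives a feasible solution. No item is placed twice, because placed items become processed. Every opened stack is cut from exactly one chain, where it fits. The core of every chain can hold the child node. Finally, the contents of each bin have a guillotine packing in that bin.

It remains to exhibit a good path. Take the role function and the skeleton of Lemma 3.1. For $t=0,\dots,T$, do the following.

1. Open the stacks whose windows begin at $t$.
2. Cut the stacks with cutting time $t$ in chain order, skipping the spacers.
3. If $t\ge1$, process the items of $S_t\setminus S_{t-1}$ in order of index, placing each packed item in its bin.
4. Close the stacks whose windows end at $t$.

The intermediate processed sets have the form $S_{t-1}\cup(S_t\cap\{1,\dots,j\})$, so they belong to $\mathcal F$. By property 1, all thicknesses lie in $\mathcal D$. By property 2, at most $K$ stacks are open at any time. An item of a chain arrives while its stack is open.

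This is therefore a valid path, and its profit is $(1-O(\varepsilon))\mathrm{OPT}$. Rescaling $\varepsilon$ finishes the proof. ∎

## 4 Conclusion and Open problems

We have given a PTAS for two-dimensional guillotine knapsack, answering the question in [14]. The exponent of the running time grows very quickly with $1/\varepsilon$, mainly because of the repeated use of Observation 2.6. It would be interesting to make the exponent polynomial in $1/\varepsilon$. Another question is whether a PTAS exists when each item has a multiplicity given in binary.

## A Tools

### A.1 Next Fit Decreasing Height

The Next Fit Decreasing Height algorithm (NFDH) places items on shelves, so its packings are guillotine separable. Both parts of the next lemma are standard, and proofs appear in the appendix of [14].

**Lemma A.1 ([5, 14]).**

1. *NFDH packs items of width at most $a$, height at most $h$ and total area $v$ into a strip of width $a$ and height at most $2v/a+h$.*
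2. *If all items have width at most $\gamma a$ and height at most $\gamma b$, and their total area is at most $(1-2\gamma)ab$, then NFDH packs them into an $a\times b$ box.*

### A.2 Trimming

**Observation A.2.** *Suppose that objects have total size at most $(1+O(\varepsilon))C$ and that each has size $O(\varepsilon)C$. Then some subset of total size at most $C$ retains a $1-O(\varepsilon)$ fraction of their profit.*

To see this, sort the objects by decreasing profit per unit size and keep the longest prefix that fits.

### A.3 Proof of Lemma 2.5

By symmetry and scaling, assume that the box is a unit square and that all items have height at most $\theta$. Call an item *wide* if its width exceeds $\varepsilon^2$, and *narrow* otherwise. The wide items have total height at most $\varepsilon^{-2}$.

Sort the wide items by non-increasing width, and divide them into consecutive groups $G_0,\dots,G_g$. Each group has total height at most $\varepsilon+\theta$, and each but the last has total height at least $\varepsilon$. Thus $g\le\varepsilon^{-3}$. Let $\omega_j$ be the largest width in $G_j$.

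Consider a horizontal line through the packing. For every item of $G_j$ that it meets, with $j<g$, record a *column* for $G_{j+1}$ of width $\omega_{j+1}$. The columns of a line have total width at most $1$.

For every multiset of columns that occurs, create a shelf whose height is the measure of the lines producing that multiset. These shelves have total height $1$. The columns for each $G_j$ with $j\ge1$ have total height at least $\varepsilon$. Each column is no wider than the item it replaces, so the area outside the columns is at least the total area of the narrow items.

Add a shelf of height $\varepsilon$ with one full-width column for $G_0$, and a shelf of height $3\varepsilon$ with no columns. The number of shelves is at most an integer $\kappa$ that depends only on $\varepsilon$. Define $\theta=\varepsilon^2/\kappa$, and increase the height of every shelf by $\theta/\varepsilon$. The total height is now at most $1+5\varepsilon$.

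Each column has grown by at least $2\theta$. So next-fit assigns every group to its columns, which become horizontal containers.

Use the part of a shelf outside its columns as an area container whenever its width is at least $\varepsilon$. If the narrow items have area $v\le1$, these containers have total area at least $v+2\varepsilon$. Each side of a narrow item is at most $\varepsilon$ times the corresponding side of each such container. Next-fit by area therefore fills a container to at least a $1-\varepsilon^2$ fraction before moving on, and so it assigns all narrow items.

Finally, multiply all shelf heights by $1-6\varepsilon$. The total height becomes at most $1-\varepsilon$, which leaves an empty box of size $1\times\varepsilon$. Each item uses an $O(\varepsilon)$ fraction of its container, so Observation A.2 restores all capacities at the loss of an $O(\varepsilon)$ fraction of the profit. The items in area containers still have sides at most $2\varepsilon$ times those of their container. Horizontal cuts separate the shelves, and vertical cuts separate the containers within each shelf. ∎
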